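\documentclass[12pt,leqno]{article}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theo}{\bf Theorem}[section]
\newtheorem{lem}[theo]{\bf Lemma}
\newtheorem{pro}[theo]{\bf Proposition}
\newtheorem{cor}[theo]{\bf Corollary}
\newtheorem{defi}[theo]{\bf Definition}
\newtheorem{rem}[theo]{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\partial}
\newcommand{\A}{{\mathcal A}}
\newcommand{\Od}{{\mathcal O}}
\newcommand{\En}{{\mathcal E}}
\newcommand{\Preg}{{\mathcal P}_{\rm reg}}
\newcommand{\Psing}{{\mathcal P}_{\rm sing}}
\newcommand{\Tl}{\underline{\Theta}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\avg}{\mathop{\rlap{\,--}\!\int}\nolimits}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1}\par\nobreak\noindent}
\newcommand{\step}[1]{\par\noindent{\bf Step #1}\par\nobreak\noindent}
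\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\title{\bf Pointwise estimates for the Stefan problem with convection.
Regularity of the melting front at almost every time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\small\bf Abstract}
\noindent{\small We consider ice melting in a moving incompressible liquid, in dimension $n=2$ or $3$. The velocity has finite viscous dissipation and vanishes on the ice, but it need not solve any equation. We prove that if it satisfies the Ladyzhenskaya--Prodi--Serrin condition $v\in L^a_tL^b_x$, with $2/a+n/b\le 1$ and $4\le b<\infty$, then at almost every time the melting front has no singular point and is a $C^{1,\beta}$ hypersurface. This covers finite energy Navier--Stokes flows in the plane and Stokes flows in space. The scaling of the condition is sharp: in every supercritical space there is a three-dimensional flow of finite energy which carves a conical singularity that lasts for an interval of time. The proof rests on pointwise estimates for a parabolic obstacle problem with a memory term. Dimension three is borderline, and there we combine these estimates with a Sard type argument which uses the no-slip condition.}

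\medskip
\noindent{\small{\bf AMS Classification:} 35R35, 80A22, 35Q35.}\\
\noindent{\small{\bf Keywords:} Stefan problem, convection, obstacle problem, singular times, pointwise regularity.}

\section{Introduction}

\subsection{The Stefan problem with convection}

Let $n\in\{2,3\}$ and let $D\subset\R^n$ be a bounded open set which is filled with ice at time $0$. We write $\theta$ for the temperature, $\chi$ for the liquid fraction and $v$ for the velocity. We study distributional solutions in $D\times(-\infty,T)$ of
\begin{equation}\label{eq:stefan}
\left\{\begin{array}{l}
\dd_t(\theta+\chi)+\div(\theta v)=\Delta\theta,\qquad \div v=0,\\[1mm]
\theta\ge0,\quad 0\le\chi\le1,\quad \chi=1\ \mbox{ a.e. in }\{\theta>0\},\\[1mm]
v=0\ \mbox{ a.e. in }\{\chi=0\},\qquad \theta=\chi=0\ \mbox{ for }t<0,\\[1mm]
\theta\in L^\infty,\qquad \theta,\ v\in L^2(0,T;H^1(D)).
\end{array}\right.
\end{equation}
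Nothing is prescribed on $\dd D$, so (\ref{eq:stefan}) describes any one-phase melting process away from the initial liquid. Our assumption on the flow is the Ladyzhenskaya--Prodi--Serrin condition
\begin{equation}\label{eq:LPS}
v\in L^a(0,T;L^b(D))\quad\mbox{with}\quad \frac2a+\frac nb\le1,\quad 4\le b<\infty .
\end{equation}

When $v=0$, the front is smooth outside a closed set of singular points, by the work of Caffarelli \cite{Caf77} and Kinderlehrer and Nirenberg \cite{KN77}. Singular points do occur, and it is natural to ask how often. Figalli, Ros-Oton and Serra \cite{FRS24} proved that in $\R^3$ there are none at almost every time. This was extended to $\R^4$ by Colombo \cite{Col25}, and to a latent heat which is Lipschitz in space by Mart\'inez and Ros-Oton \cite{MR26}. A recent preprint of Long \cite{Lon26} shows that the singular times have dimension zero for every $n$. It also allows smooth coefficients in the equation for the time integral of $\theta$, under a one-sided condition on their time derivatives. All these results use the fact that this integral solves an obstacle problem, which is no longer true when heat is carried by a flow.

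For melting with convection, the literature deals mainly with existence of weak solutions, uniqueness and continuity of the temperature; see \cite{CDK83,DF86,DO93,BCD21}. For the Hele-Shaw flow with a regular drift, flat and Lipschitz fronts are studied in \cite{KZ22,Zha26}. We know of no earlier result on the singular times of (\ref{eq:stefan}) with $v\ne0$. Our main result is the following.

\begin{theo}\label{th:main}{\bf (Regularity at almost every time)}\\
Let $n\in\{2,3\}$ and assume (\ref{eq:stefan}) and (\ref{eq:LPS}). Then $\theta$ is continuous, and there is $\beta\in(0,1)$, depending only on $n$ and $b$, such that the following holds for almost every $t\in(0,T)$. Near each point of $D\cap\dd\{\theta(\cdot,t)>0\}$, the set $\{\theta(\cdot,t)>0\}$ is, after a rotation, the epigraph of a $C^{1,\beta}$ function.
\end{theo}

The statement is local, so the inequalities of Ladyzhenskaya and Sobolev give at once:

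\begin{cor}{\bf (Viscous flows)}\\
The conclusion of Theorem \ref{th:main} holds for every solution of (\ref{eq:stefan}) such that\\
{\bf i)} $n=2$ and $v\in L^\infty(0,T;L^2(D))$, or\\
{\bf ii)} $n=3$ and $v\in L^4(0,T;H^1(D))$.
\end{cor}

Case i) contains the finite energy solutions of the planar Stefan--Navier--Stokes system. Case ii) contains the coupling with the quasi-static Stokes system driven by buoyancy in a bounded container, because the energy inequality then bounds $\|\nabla v(t)\|_{L^2}$ by $C\|\theta\|_{L^\infty}$. Finite energy alone does not suffice in space.

\begin{theo}\label{th:sharp}{\bf (Supercritical flows create lasting singularities)}\\
Let $a,b\in[1,\infty]$ with $2/a+3/b>1$. There is a solution of (\ref{eq:stefan}) with $D=B_1\subset\R^3$, $T=2$ and $v\in L^\infty_tL^2_x\cap L^a_tL^b_x$, such that
$$B_1\cap\{x_3>2|x'|\}\subset\{\theta(\cdot,t)>0\}\subset\{x_3\ge|x'|\}\quad\mbox{for every } t\in[1,2).$$
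\end{theo}

\begin{rem}
The velocity in Theorem \ref{th:sharp} is prescribed, and we do not claim that it solves the Navier--Stokes equations. Three-dimensional Leray solutions which violate (\ref{eq:LPS}) are therefore left open. We also do not treat the exponents $n\le b<4$ or higher regularity of the front.
\end{rem}

\subsection{An obstacle problem with memory}

Decreasing $a$, we may assume equality in (\ref{eq:LPS}). Set
$$u(x,t)=\int_{-\infty}^t\theta(x,s)\,ds,\qquad F(x,t)=\int_{-\infty}^t(\theta v)(x,s)\,ds .$$
We shall see that $\{u>0\}=\{\theta>0\}$ and
\begin{equation}\label{eq:obst}
\Delta u-u_t=\chi_{\{u>0\}}+\div F,\qquad u\ge0,\qquad u_t\ge0 .
\end{equation}
The term $\div F$ depends on the whole history of the flow, and we have no modulus of continuity for it on any open set. It does have a pointwise modulus, in $L^{4/3}$ average, at suitable points of $\Gamma=\dd\{u>0\}$. Hypotheses of this kind were introduced for the parabolic obstacle problem by Lindgren and Monneau \cite{LM11,LM15}, in $L^p$ average with $p>(n+2)/2$, and their work is our starting point.

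\begin{defi}{\bf (Ordinary time)}\\
We call $t_0$ ordinary if $\ \sup_{\tau>0}\ \tau^{-1}\int_{t_0-\tau}^{\min(T,t_0+\tau)}\|v(t)\|_{L^b(D)}^a\,dt<\infty$.
\end{defi}

Almost every time is ordinary. Let
$$\Preg=\left\{\tfrac12(x\cdot e)_+^2:\ |e|=1\right\},\qquad \Psing=\left\{\tfrac12x\cdot Ax:\ A\ge0,\ {\rm tr}\,A=1\right\}.$$

\begin{theo}\label{th:point}{\bf (Pointwise estimates at ordinary times)}\\
Assume (\ref{eq:stefan}) and (\ref{eq:LPS}), and let $X=(x_0,t_0)\in\Gamma$ with $t_0$ ordinary. There is $p_X\in\Preg\cup\Psing$ such that
\begin{equation}\label{eq:exp}
\|u(X+\cdot)-p_X\|_{L^\infty(Q_r^-)}=o(r^2)\quad\mbox{as } r\to0 .
\end{equation}
{\bf i) Regular points.} If $p_X\in\Preg$, the error in (\ref{eq:exp}) is $O(r^{2+\beta})$, and $\{u(\cdot,t_0)>0\}$ is a $C^{1,\beta}$ epigraph near $x_0$.\\
{\bf ii) Sheet points.} If $p_X=\frac12(x\cdot e_X)^2$ for a unit vector $e_X$, the error in (\ref{eq:exp}) is $O(r^{2+\beta})$.
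\end{theo}

The main difficulty in Theorem \ref{th:main} comes from the sheet points in $\R^3$. They lie on surfaces, so we need their times to differ by $o(r^2)$, on average, when their distance is $r$. Theorem \ref{th:point} only leads to $r^{1+\beta}$, and the direct estimate of the memory term would only lead to $r^2$ even for a bounded velocity. We gain the rest from the fact that the sheet of ice slows the liquid down, so that a large memory term costs viscous dissipation. A Carleson estimate then shows that the memory term is negligible, except at a null set of times (Proposition \ref{pro:discard}).

Several ideas are borrowed. The monotonicity formulas are those of Weiss \cite{Wei99} and Monneau \cite{Mon03}; see also \cite{Bla06,LM15}. The second blow-up and its orthogonality relations come from Figalli and Serra \cite{FS19}. The curved comparison polynomials, and the use of expansions to estimate differences of singular times, come from \cite{FRS20,FRS24}. We use no frequency formula. It is replaced by Lemma \ref{lem:liouville}, which is a parabolic relative of the frequency gap of Franceschini and Savin \cite{FrS24}. The iteration in Section \ref{sec:sheet} is in the spirit of \cite{DS20}, and the final counting uses mean porosity as in \cite{KR97}.

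\subsection{Organization of the paper}

Section \ref{sec:class} lists the known results that we use. Sections \ref{sec:growth} and \ref{sec:nondeg} contain growth estimates for $u$ and lower bounds for $\theta$. Theorem \ref{th:point} is proved in Sections \ref{sec:blow} and \ref{sec:comp}. In Section \ref{sec:sheet} we compare the temperature near a sheet point at different scales and times, and in Section \ref{sec:decay} we prove the decay estimates. Theorems \ref{th:main} and \ref{th:sharp} are proved in Sections \ref{sec:main} and \ref{sec:sharp}.

\subsection{Notation}
$$\begin{array}{ll}
H=\Delta-\dd_t,\quad L=\dd_t+v\cdot\nabla-\Delta&\mbox{- the two parabolic operators}\\
G(x,\tau)=(4\pi\tau)^{-n/2}e^{-|x|^2/4\tau}&\mbox{- the heat kernel}\\
Q_r^-(X)=B_r(x_0)\times(t_0-r^2,t_0]&\mbox{- a past cylinder at }X=(x_0,t_0)\\
Q_r(X)=B_r(x_0)\times(t_0-r^2,t_0+r^2)&\mbox{- a full cylinder}\\
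\|f\|_{m,r}=\big(\avg_{B_r(x_0)}|f|^m\big)^{1/m}&\mbox{- an averaged norm in space}\\
m(X,r)=\sup_{Q_r^-(X)}u&\mbox{- the size of the solution}\\
M(X,r)=r\,\sup_{t\le t_0}\|F(\cdot,t)\|_{4,r}&\mbox{- the size of the memory term}\\
\Pi=\{x_n=0\},\quad x=(x',x_n)&\mbox{- the reference hyperplane}
\end{array}$$
We call $f$ subcaloric if $Hf\ge0$. Note that $M$ is nondecreasing in $r$. In Sections \ref{sec:growth}--\ref{sec:main} we fix a solution, points range over a compact set $D'\times[0,T']\subset D\times[0,T)$, and radii are less than a small $r_0$. Constants may depend on the solution and on this compact set.

\section{Classical results}\label{sec:class}

The norm in (\ref{eq:LPS}) is invariant under the scaling $v\mapsto rv(rx,r^2t)$. Since $a<\infty$, it tends to zero uniformly on time intervals of vanishing length. The first theorem thus applies at all small scales; see \cite{NU11} and \cite[Chapter III]{LSU}.

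\begin{theo}\label{th:drift}{\bf (Equations with a critical drift)}\\
Let $\div v=0$ and $\|v\|_{L^a_tL^b_x(Q_1^-)}\le1$. If $f\ge0$ and $Lf\le0$ weakly in $Q_1^-$, then for $\rho<1$
$$\|f\|_{L^\infty(Q_\rho^-)}+\|\nabla f\|_{L^2(Q_\rho^-)}\le C_\rho\int_{Q_1^-}f .$$
Nonnegative solutions of $Lf=0$ satisfy the interior Harnack and H\"older estimates, with constants independent of $v$.
\end{theo}

\begin{theo}\label{th:div}{\bf (Data in divergence form)}\\
If $H\phi=f+\div F$ in $Q_r^-$ and $\phi=0$ on the parabolic boundary, then
$$|\phi|\le C\Big(r^2\|f\|_{L^\infty}+r\sup_t\|F(\cdot,t)\|_{4,r}\Big),$$
and a scaled H\"older norm of $\phi$ has the same bound. The same holds for the Laplacian in $B_r$, and in that case $r\|\nabla\phi\|_{4,r}$ also has this bound.
\end{theo}
Here we use $4>n$; see \cite[Chapter III]{LSU}. We call $U\ge0$ an {\it exact solution} if $HU=\chi_{\{U>0\}}$. Exact solutions are closed under locally uniform limits, and satisfy $\sup_{Q_r^-(Y)}U\ge r^2/(2n+1)$ when $U(Y)>0$.

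\begin{theo}\label{th:exact}{\bf (Exact solutions)}\\
{\bf i)} Let $U$ be an exact solution in $\R^n\times(-\infty,0]$ with $U_t\ge0$, $U(0)=0$ and $U\le C(1+|x|^2)$. Then $U_t=0$ and $0\le D^2U\le I$. If $U$ is nonzero and homogeneous of degree two, then $U\in\Preg\cup\Psing$.\\
{\bf ii)} There are dimensional constants $\delta_0,\gamma\in(0,1)$ and $C$ with the following property. Let $U$ be an exact solution in $Q_1^-$ at uniform distance at most $\delta_0$ from $\Preg$. Then for each $Y\in Q_{1/2}^-\cap\dd\{U>0\}$ there is $P\in\Preg$ with $|U(Y+\cdot)-P|\le C\rho^{2+\gamma}$ in $Q_\rho^-$ for all $\rho\le1/2$.
\end{theo}
For i) see \cite{Caf77,CF79,Caf98}. In ii), flatness at all smaller scales is given by \cite{CPS04}, and the rate then follows from the main theorem of \cite{LM11} with constant right hand side.

\section{Growth estimates}\label{sec:growth}

\begin{lem}\label{lem:red}{\bf (The equation for $u$)}\\
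We have $L\theta\le0$. The function $u$ is continuous and solves (\ref{eq:obst}), and $\chi=\chi_{\{u>0\}}$ a.e. In $\{u>0\}$ the temperature is continuous and positive, and $L\theta=0$.
\end{lem}

\pf{Lemma \ref{lem:red}}
The enthalpy $e=\theta+\chi$ satisfies $\theta=(e-1)_+$ and $e_t\in L^2_tH^{-1}_x$. Let $\Phi(0)=0$ and $\Phi'(s)=\min(s/\delta,1)$. The chain rule \cite{AL83} for the convex $C^1$ function $e\mapsto\Phi((e-1)_+)$ gives $L\Phi(\theta)\le0$. As $\delta\to0$ we get $L\theta\le0$, that is, $\chi_t\ge0$. Hence $\chi=1$ a.e. in $\{u>0\}$.

Integration in time gives
\begin{equation}\label{eq:ell}
\Delta u=\theta+\chi+g,\qquad g=\div F=\int_{-\infty}^tv\cdot\nabla\theta\,ds,
\end{equation}
with $F\in L^\infty_tL^4_x$ and $g\in L^\infty_tL^{4/3}_x$. So $u$ is locally H\"older in $x$, it is Lipschitz in $t$, and $u(\cdot,t)\in W^{2,4/3}_{\rm loc}$. Almost everywhere in $\{u=0\}$ we have $\Delta u=\theta=g=0$, and thus $\chi=0$. In the open set $\{u>0\}$ we now have $L\theta=0$. If $u(x,t)>0$, there is $s<t$ with $u(x,s)>0$ and $\theta(x,s)>0$. The Harnack inequality along the vertical segment gives $\theta(x,t)>0$.\qed

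From now on $\theta=0$ everywhere in $\{u=0\}$. Given $X$ and $r$, we put for $j\ge0$
$$I_j=(t_0-(j+1)r^2,t_0-jr^2],\qquad S_j=\sup_{B_r(x_0)\times I_j}\theta,\qquad \e_j=\|v\|_{L^a(I_j;L^b(D))}.$$
H\"older's inequality and Theorem \ref{th:drift} give
\begin{equation}\label{eq:holder}
\frac1r\int_{I_j}\|v\|_{4,r}\,dt+\Big(\int_{I_j}\|v\|_{4,r}^2\,dt\Big)^{\frac12}\le C\e_j,
\end{equation}
\begin{equation}\label{eq:Sj}
S_j+\Big(\int_{I_j}\|\nabla\theta\|_{2,r}^2\,dt\Big)^{\frac12}\le\frac C{r^2}\int_{I_j\cup I_{j+1}}\avg_{B_{3r/2}(x_0)}\theta .
\end{equation}
The right hand sides of (\ref{eq:Sj}) add up to at most $Cr^{-2}m(X,2r)$. Multiplying the two estimates and summing in $j$, we obtain
\begin{equation}\label{eq:memory}
M(X,r)+r^2\sup_{t\le t_0}\|g(\cdot,t)\|_{4/3,r}\le C\,\Big(\sup_{j:\,S_j>0}\e_j\Big)\,m(X,2r).
\end{equation}
The supremum of the $\e_j$ tends to zero with $r$, uniformly in $X$.

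\begin{pro}\label{pro:growth}{\bf (Quadratic growth and blow-up limits)}\\
If $u(X)=0$, then $m(X,r)\le Cr^2$. If $X\in\overline{\{u>0\}}$, then $m(X,r)\ge c_1r^2$ with $c_1>0$ dimensional. If $X_k\in\Gamma$ and $r_k\to0$, a subsequence of $r_k^{-2}u(X_k+(r_kx,r_k^2t))$ converges locally uniformly in $\{t\le0\}$ to a stationary convex exact solution $U$, and $0\in\dd\{U>0\}$. Finally, $\theta$ is continuous.
\end{pro}

\pf{Proposition \ref{pro:growth}}
\step{1: Upper bound}
If it fails, there are zeros $X_k$ of $u$ and $r_k\to0$ such that $m_k=m(X_k,r_k)$ satisfies $m_k/r_k^2\to\infty$ and $m(X_k,Rr_k)\le R^2m_k$ for $1\le R\le r_0/r_k$. By (\ref{eq:memory}) and Theorem \ref{th:div}, the rescalings of $u/m_k$ subconverge to a nonnegative caloric function. It vanishes at the origin and its supremum on $Q_1^-$ is $1$. The strong maximum principle forbids this.

\step{2: Comparison with an exact solution}
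Let $U$ be the exact solution in $Q_r^-(X)$ which equals $u$ on the parabolic boundary, and let $H\phi=\div F$ with zero boundary values. Where $u-\phi-U>\|\phi\|_\infty$ we have $u>0$, hence $H(u-\phi-U)\ge0$. Where $u-\phi-U<-\|\phi\|_\infty$ we have $U>0$, hence $H(u-\phi-U)\le0$. Both sets are therefore empty, and
\begin{equation}\label{eq:compare}
|u-U|\le CM(X,r)\quad\mbox{in }Q_r^-(X).
\end{equation}

\step{3: Conclusion}
If $m(X,2r)\le4c_1r^2$ with $c_1$ small, then $U=0$ in $Q_{r/2}^-(X)$. By (\ref{eq:compare}) and (\ref{eq:memory}), $m(X,r/2)\le m(X,2r)/16$. This can be iterated and gives $u(X)=0$, which proves the lower bound. The statement on limits follows from the two bounds, (\ref{eq:compare}) and Theorem \ref{th:exact} i).

For $X\in\Gamma$, the stationarity of the limits gives $\avg_{Q_r^-(X)}\theta\to0$. As $\theta$ is bounded, its mean on $Q_r^-(x_0,t_0+\delta r^2)$ is at most $o(1)+C\delta$. By Theorem \ref{th:drift}, $\theta$ tends to zero at $X$.\qed

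\section{Non-degeneracy of the temperature}\label{sec:nondeg}

Let $c_0\in(0,c_1)$ be a small dimensional constant. For $X\in\Gamma$ and $t\in[t_0,T']$ we set
$$\Tl(r,t)=\inf\left\{\theta(x,s):\ (x,s)\in Q_r(x_0,t),\ u(x,t_0)\ge c_0r^2\right\}.$$

\begin{pro}\label{pro:lower}{\bf (Lower bound for the temperature)}\\
Let $\mu=1$. For every $\e>0$ there is $c_\e>0$, independent of $X$ and $t$, such that
$$\Tl(\rho r,t)\ge c_\e\,\rho^{\mu+\e}\,\Tl(r,t)\quad\mbox{for }\rho\le\tfrac18,\qquad\mbox{and}\qquad \Tl(r,t)\ge c_\e\,r^{\mu+\e}.$$
If (\ref{eq:exp}) holds with $p_X\in\Psing$ of rank at least two, we can take $\mu=0$, with $c_\e$ depending on $X$.
\end{pro}

\pf{Proposition \ref{pro:lower}}
By Proposition \ref{pro:growth}, $u\ge c_0r^2/2$ on the set which defines $\Tl(r,t)$. So $\Tl$ is bounded below when $r$ is. By iteration it suffices to find $c>0$ such that, for every $\rho_0>0$,
\begin{equation}\label{eq:onestep}
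\Tl(\rho r,t)\ge c\rho^\mu\,\Tl(r,t)\quad\mbox{if }\rho_0\le\rho\le\tfrac18\mbox{ and }r\le r(\rho_0).
\end{equation}
Consider any sequence of points and times, and radii $r\to0$. Let $U$ be a limit as in Proposition \ref{pro:growth}, and let $K=\{U=0\}$, a convex set which contains $0$. We rescale $\min(\theta/\Tl(r,t),1)$ from $Q_r(x_0,t)$ to $Q_1$. These functions are supersolutions in the liquid, and the rescaled drifts tend to zero. A weak limit $\vartheta$ is thus supercaloric in $(B_1\setminus K)\times(-1,1)$, and $\vartheta=1$ where $U>c_0$.

Let $x\in B_{1/4}\setminus K$ and let $\bar x$ be its projection on $K$. The open half ball of radius $1/2$ with center $\bar x$ and axis $x-\bar x$ does not meet $K$. There $\Delta U=1$, $U\ge0$ and $|\nabla U|\le1$. So, if $c_0$ is small, it contains a ball of fixed radius in which $U>c_0$. Hopf's lemma gives
$$\vartheta(x,s)\ge c\,\dist(x,K)^\mu\quad\mbox{for }x\in B_{1/4}\setminus K,\ s>-\tfrac12,$$
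with $\mu=1$. If $K$ is a subspace of codimension at least two, it is removable for $\vartheta$, and this holds with $\mu=0$. Finally, $U(x)\ge c_0\rho^2$ implies $\dist(x,K)\ge c\rho$. The Harnack inequality at scale $c\rho r$ bounds $\theta$ from below by its mean on an earlier cylinder, and (\ref{eq:onestep}) follows.\qed

\begin{cor}\label{cor:speed}{\bf (The front does not stop)}\\
If $X\in\Gamma$, and $u(x,t)=0$ with $|x-x_0|\le r$, then $t-t_0\le C_\e r^{2-\mu-\e}$. Moreover $u=0$ in $B_r(x_0)$ before the time $t_0-C\sqrt r$.
\end{cor}

\pf{Corollary \ref{cor:speed}}
Choose $y\in B_r(x_0)$ with $u(y,t_0)\ge c_0r^2$. If $t\ge t_0$, then $c_\e r^{\mu+\e}(t-t_0)\le u(y,t)\le Cr^2$. For the second statement, suppose that $s<t_0$ and $u(\cdot,s)\not\equiv0$ in $B_r(x_0)$. Then $B_r(x_0)\times\{s\}$ contains a point of $\Gamma$, and we apply the first statement at that point.\qed

Let $\alpha=1/(2a)$. If $X\in\Gamma$ and $t_0$ is ordinary, then for every fixed $K$
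\begin{equation}\label{eq:window}
\|v\|_{L^a(\{|t-t_0|\le K\sqrt r\};L^b(D))}\le Cr^\alpha .
\end{equation}
By Corollary \ref{cor:speed}, only such times contribute to (\ref{eq:memory}). Hence
\begin{equation}\label{eq:modulus}
r^{-2}M(X,r)+\sup_{t\le t_0}\|g(\cdot,t)\|_{4/3,r}\le Cr^\alpha .
\end{equation}
The constants here depend on $t_0$ but not on $x_0$. This is the pointwise modulus announced in the introduction.

\section{Regular and singular points}\label{sec:blow}

Here we prove Theorem \ref{th:point}, apart from ii). Let $t_0$ be ordinary and put
$$N(X,r)=r^{-2}\inf_{P\in\Preg}\|u(X+\cdot)-P\|_{L^\infty(Q_r^-)} .$$

\pf{(\ref{eq:exp}) and of Theorem \ref{th:point} i)}
\step{1: The case where one blow-up belongs to $\Preg$}
We may take $\delta_0$ small in Theorem \ref{th:exact}. Suppose that $N(X,r)\le\delta_0/2$ with $r$ small, and rescale $Q_r^-(X)$ to $Q_1^-$. By (\ref{eq:compare}) and (\ref{eq:modulus}), $|u-U|\le Cr^\alpha$ for an exact solution $U$. Let $y$ be a free boundary point of $U(\cdot,0)$ closest to the origin, so that $|y|\le C\sqrt{\delta_0}$.

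We claim that $|y|^2\le Cr^\alpha$. If $U(0)=0$, then $U(\cdot,0)=0$ in $B_{|y|}$, and the claim follows from the lower bound for $m$. Otherwise $B_{|y|}$ is an interior ball at $y$. The half-space solution at $y$ then has direction $-y/|y|$, so $|y|^2/4\le U(0)\le Cr^\alpha$. Theorem \ref{th:exact} ii) now gives
\begin{equation}\label{eq:flat}
N(X,\rho r)\le C\left(\rho^\gamma+r^{\alpha/2}/\rho\right)\quad\mbox{for }r^{\alpha/2}\le\rho\le\tfrac18 .
\end{equation}
Fix $\rho_0\le1/8$ with $C\rho_0^\gamma\le\delta_0/4$. By induction, $N(X,s)\le\delta_0/2$ for all $s\le\rho_0r$. Applying (\ref{eq:flat}) at each such $s$, with $\rho=s^{\alpha/4}$, we get $N(X,s)\le Cs^\beta$ for some $\beta>0$.

The hypothesis on $N(X,r)$ is stable, so this bound holds uniformly at the points of $\Gamma\cap\{t=t_0\}$ near $X$. Summation over dyadic scales gives the expansion at each of them, with a normal of class $C^\beta$. In a ball of radius $s$ around such a point, outside a slab of width $Cs^{1+\beta/2}$, we have $u>0$ on one side. By Proposition \ref{pro:growth} we have $u=0$ on the other side. This proves i).

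\step{2: The Weiss formula}
Let $X=0$, and let $\zeta(x)$ be a cut-off which equals $1$ in $B_{r_0/2}$ and is supported in $B_{r_0}$. Put
$$w(y,s)=e^s(\zeta u)(e^{-s/2}y,-e^{-s}),\qquad {\mathcal L}=\Delta-\tfrac12y\cdot\nabla,\qquad d\omega=G(y,1)\,dy .$$
Then $w_s={\mathcal L}w+w-\chi_{\{w>0\}}+f$, where $f=-g$ in the region where $\zeta=1$. For $R\ge1$, Proposition \ref{pro:growth} gives $w\le CR^2$ in $B_R$. By (\ref{eq:ell}) and Theorem \ref{th:div}, the $L^4$ averages over $B_R$ of $R|\nabla w|$ and of $w_s=w-\frac12y\cdot\nabla w+\zeta\theta$ are at most $CR^2$. By (\ref{eq:modulus}), the $L^{4/3}$ average of $f$ is at most $C(Re^{-s/2})^\alpha$. Thus
$$\int|f|\,\big(1+|y|^2+|w_s|\big)\,d\omega\le Ce^{-\alpha s/2}.$$
Let $W(w)=\int(\frac12|\nabla w|^2-\frac12w^2+w)\,d\omega$. Locally $\nabla w_s\in L^{4/3}$ and $\nabla w\in L^4$, so $W(w(s))$ is absolutely continuous. Since $w_s=0$ a.e. in $\{w=0\}$,
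$$\frac d{ds}W(w)\le-\int w_s^2\,d\omega+Ce^{-\alpha s/2}.$$
As $W(w)$ is bounded, it has a limit, and every blow-up at $X$ is homogeneous. By Theorem \ref{th:exact} i), every blow-up belongs to $\Preg\cup\Psing$.

\step{3: The Monneau formula}
Assume that all blow-ups belong to $\Psing$. Each $p\in\Psing\cup\{1\}$ satisfies ${\mathcal L}p+p=1$ and $W(p)=\frac12$. By lower semicontinuity, $W(w(s))\ge\frac12-Ce^{-\alpha s/2}$. With the norm of $L^2(d\omega)$, we compute
\begin{equation}\label{eq:monneau}
\frac12\frac d{ds}\|w-p\|^2=1-2W(w)-\int_{\{w=0\}}p\,d\omega+\int f(w-p)\,d\omega\le Ce^{-\alpha s/2}.
\end{equation}
Taking for $p$ one blow-up, we see that there is no other. This gives (\ref{eq:exp}).\qed

\section{A compactness result and a Liouville theorem}\label{sec:comp}

A {\it sheet point} is a point $X$ as in Theorem \ref{th:point} ii). In particular its time is ordinary. At such a point we use coordinates in which $x_0=0$ and $e_X=e_n$. Let $\Od=\Od_X$ be the space of harmonic polynomials of degree at most three which are odd in $x_n$. For $h\in\Od$ we set
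$$P_h=\tfrac12\left(x_n+h/x_n\right)^2\ge0 .$$
If $\delta=r^{-2}\|h\|_{L^\infty(B_r)}$ is small, then $\{P_h=0\}\cap B_r$ is a graph of height $O(\delta r)$ and slope $O(\delta)$, and
\begin{equation}\label{eq:Ph}
|P_h-p_X-h|+r^2|\Delta P_h-1|\le C\delta^2r^2\quad\mbox{in }B_r .
\end{equation}

We call a locally bounded function $q$ {\it admissible} if
$$Hq=0\ \mbox{ off }\Pi,\qquad Hq\le0,\qquad H|q|\ge0,\qquad q_t\ge0,$$
and $q_-\to0$ locally uniformly as $x_n\to0$. The measure $Hq$ is carried by $\Pi$, so it is invariant under the reflection in $\Pi$. Hence {\it the odd part of an admissible function is caloric.} We write $q^e$ for the even part.

\begin{lem}\label{lem:comp}{\bf (Compactness)}\\
Let $X_k$ be sheet points, $r_k\to0$, $h_k\in\Od$ and $E_k>0$, and suppose that
$$q_k(x,t)=E_k^{-1}\big(u(X_k+\cdot)-p_{X_k}-h_k\big)(r_kx,r_k^2t)$$
is bounded in $L^\infty(Q_R^-)$. Assume that
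$$E_k=o(r_k^2),\qquad r_k^{-2}\|h_k\|^2_{L^\infty(B_{r_k})}+M(X_k,Rr_k)=o(E_k).$$
Then a subsequence converges locally uniformly in $Q_R^-\setminus\Pi$ to an admissible function $q$. With a dimensional constant $C$, for all $h\in\Od$ and $\rho\le R/4$,
\begin{equation}\label{eq:nonconc}
\limsup_k\|q_k-h\|_{L^\infty(Q_\rho^-)}\le C\|q-h\|_{L^\infty(Q_{2\rho}^-)} .
\end{equation}
\end{lem}

\pf{Lemma \ref{lem:comp}}
Let $P=P_{h_k}$, and let $H\phi=\div F+1-\Delta P$ in $Q^-_{Rr_k}(X_k)$ with zero boundary values. By (\ref{eq:Ph}), $\|\phi\|_\infty=o(E_k)$. The function $z=u-P-\phi$ satisfies $Hz=-\chi_{\{u=0\}}$. If $z>\|\phi\|_\infty$ at a point, then $u>0$ there. So
$$z_1=(z-\|\phi\|_\infty)_+\quad\mbox{and}\quad z_2=(z+\|\phi\|_\infty)_-$$
are subcaloric, and $z_2=0$ on $\{P=0\}$. The set $\{u=0\}$ lies in $\{P\le CE_k\}$, which collapses to $\Pi$ after rescaling. This gives the convergence off $\Pi$, hence in $L^1_{\rm loc}$, and the differential inequalities for $q$. The boundary H\"older estimate for $z_2$ on each side of the graph $\{P=0\}$ gives the condition on $q_-$. The mean value inequality for $z_1+z_2$ gives (\ref{eq:nonconc}) for $h=0$. For general $h$, we replace $h_k$ by $h_k+E_kh(\cdot/r_k)$.\qed

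\begin{lem}\label{lem:liouville}{\bf (No growth between two and three)}\\
Let $q$ be admissible in $\R^n\times(-\infty,0]$. Suppose that $|q^e|\le C(R^2+R^\lambda)$ in $Q_R^-$ for all $R>0$, where $2<\lambda<3$, and that
$$\limsup_{\tau\to0}\int q(x,-\tau)\,\dd_n^2G(x,\tau)\,dx\ge0 .$$
Then $q^e=0$.
\end{lem}

\pf{Lemma \ref{lem:liouville}}
Consider the solution of the heat equation
$$\psi(x,\tau)=\int_0^1\big(\dd_n^2G(x,\tau)-\dd_n^2G(x+se_n,\tau)\big)\,ds .$$
As a function of $x_n$, $\dd_n^2G$ has a strict global minimum at $0$. So on $\Pi$
$$\psi<0\quad\mbox{and}\quad \dd_n\psi=\dd_n^2G(x,\tau)-\dd_n^2G(x+e_n,\tau)<0 .$$
The traces of $q^e$ from above satisfy $q^e\ge0$ and $\dd_nq^e\le0$. For $J(\tau)=\int_{\{x_n>0\}}q^e(x,-\tau)\psi(x,\tau)\,dx$, Green's formula reads
\begin{equation}\label{eq:green}
J(\tau_2)-J(\tau_1)=\int_{\tau_1}^{\tau_2}\!\!\int_\Pi\big(\psi\,\dd_nq^e-q^e\,\dd_n\psi\big),
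\end{equation}
and both terms on the right are nonnegative measures. To justify it, we first mollify $q^e$ in $(x',t)$. This keeps the signs, and the equation makes the result smooth up to $\Pi$.

As $\tau\to\infty$, $\psi$ is an average of third derivatives of $G$, so $J(\tau)=O(\tau^{(\lambda-3)/2})\to0$. Writing $\psi=\dd_n^2G+\dd_nG-\dd_nG(\cdot+e_n)$, we find as $\tau\to0$
$$J(\tau)=\frac12\int q(x,-\tau)\,\dd_n^2G(x,\tau)\,dx+O(\sqrt\tau).$$
Since $J$ is nondecreasing, it vanishes identically. By (\ref{eq:green}), both traces of $q^e$ vanish. So $q^e$ is an even caloric polynomial of degree at most two which vanishes on $\Pi$, and thus it is zero.\qed

\pf{Theorem \ref{th:point} ii)}
We may assume $\beta\le\alpha/4$. Let $E(r)$ be the left hand side of (\ref{eq:exp}), and suppose that $E(r)/r^{2+\beta}$ is unbounded. We choose $r_k\to0$ with $E_k=E(r_k)\ge r_k^{2+\beta}$ and $E(Rr_k)\le R^{2+\beta}E_k$ for $1\le R\le r_0/r_k$. By (\ref{eq:modulus}), Lemma \ref{lem:comp} applies for all $R$, with $h_k=0$. The limit $q$ is nonzero by (\ref{eq:nonconc}), and $|q|\le R^{2+\beta}$ in $Q_R^-$ for $R\ge1$.

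Note that $r_k^\alpha=o((E_k/r_k^2)^2)$. So (\ref{eq:monneau}) with $p=p_X$ gives $\int q(x,-\tau)^2G(x,\tau)\,dx\le C\tau^2$ for $\tau\le1$. The function $|q|$ lies below the solution of the heat equation with the same values at time $-4R^2$. By the Cauchy--Schwarz inequality, $|q|\le CR^2$ in $Q_R^-$ for $R\le1$.

Next we integrate (\ref{eq:monneau}) from $s$ to $\infty$, for any $p\in\Psing\cup\{1\}$:
$$\|w(s)-p_X\|^2+2\int(w(s)-p_X)(p_X-p)\,d\omega\ge-Ce^{-\alpha s/2}.$$
We take $e^{-s}=\tau r_k^2$, divide by $E_k/r_k^2\to0$ and obtain
\begin{equation}\label{eq:orth}
\int q(\sqrt\tau y,-\tau)\,(p_X-p)(y)\,d\omega\ge0\quad\mbox{for all }\tau>0 .
\end{equation}
For $p=1$ this is the hypothesis of Lemma \ref{lem:liouville}. Hence $q$ is odd and caloric, and by its growth $q=x_n\sum_{i<n}c_ix_i$. Taking for $p$ small rotations of $p_X$ in (\ref{eq:orth}), we get $c_i=0$. This is a contradiction.\qed

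\section{The temperature near a sheet point}\label{sec:sheet}

Let $X$ be a sheet point. By Theorem \ref{th:point} ii) and the monotonicity of $u$,
\begin{equation}\label{eq:slab}
\{u=0\}\cap Q_r(x_0,t)\subset\{|x_n|\le Cr^{1+\beta/2}\}\quad\mbox{for all }t\ge t_0 .
\end{equation}
Within this slab the ice may have any shape. We set
$$\Theta_X(r,t)=\sup_{Q_r(x_0,t)}\theta,\qquad\Theta(X,r)=\Theta_X(r,t_0).$$

\begin{pro}\label{pro:temp}{\bf (Doubling and almost monotonicity)}\\
There are constants $C,r_1>0$, depending on $X$, such that for $t\in[t_0,T']$ and $0<\rho\le r\le r_1$
\begin{equation}\label{eq:doubling}
\Theta_X(r,t)\le C\,(r/\rho)^{5/4}\,\Theta_X(\rho,t),\qquad \Theta_X(r,t)\le C\avg_{Q_r^-(x_0,t)}\theta .
\end{equation}
If moreover $u(\cdot,t)$ vanishes somewhere in $\overline B_r(x_0)$, then
\begin{equation}\label{eq:past}
r+\sup_{B_r(x_0)\times(-\infty,t]}\theta\le C\,\Theta_X(r,t).
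\end{equation}
\end{pro}

\pf{Proposition \ref{pro:temp}}
We drop the subscript $X$.

\step{1: Limits of the temperature}
Suppose that $r_k\to0$, $t_k\ge t_0$ and $\Theta(Rr_k,t_k)\le CR^{5/4}\Theta(r_k,t_k)$ for $1\le R\le r_0/r_k$. By (\ref{eq:slab}) and Theorem \ref{th:drift}, the functions $\theta(r_kx,t_k+r_k^2t)/\Theta(r_k,t_k)$ subconverge locally uniformly off $\Pi$ to a function $\vartheta\ge0$, which is not identically zero. It is subcaloric in $\R^{n+1}$, caloric off $\Pi$, and of polynomial growth. By the maximum principle it does not vanish identically for $t<-2$. So for $t\ge-2$ it is positive in at least one of the two half-spaces.

\step{2: Proof of (\ref{eq:doubling})}
For fixed $t$, call a dyadic radius $r$ a {\it record} if $r^{-5/4}\Theta(r,t)$ is at least as large as at all larger dyadic radii. We claim that there is $c>0$, independent of $t$, such that each record $r\le c$ satisfies
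$$\avg_{Q_r^-(x_0,t)}\theta\ge c\,\Theta(r,t),\qquad \Theta(\rho r,t)\ge\rho^{5/4}\Theta(r,t)\ \mbox{ for some dyadic }\rho\in[c,\tfrac12].$$
Indeed, along a sequence of counterexamples, the limit $\vartheta$ of Step 1 has positive mean on $Q_1^-$. By Hopf's lemma, $\sup_{Q_\rho}\vartheta>\rho^{5/4}$ for small $\rho$. This is a contradiction.

So each record $r\le c$ is followed by another one in $[cr,r/2]$. Since $c'r^{9/8}\le\Theta(r,t)\le C$ by Proposition \ref{pro:lower}, there is a record in $[r_1,c]$, with $r_1>0$ independent of $t$. Thus for each $\rho\le r_1$ there is a record in $[c\rho,\rho]$, and (\ref{eq:doubling}) follows.

\step{3: The two sides are almost comparable}
We claim that for each $\e\in(0,1)$
\begin{equation}\label{eq:sides}
\Theta(r,t)\le C_\e\,r^{-\e}\,\Tl(r,t).
\end{equation}
If not, we choose $t_k$ and $r_k\to0$ at which $r^\e\Theta/\Tl$ tends to infinity and is at least half of its supremum over larger radii. Proposition \ref{pro:lower} gives $\Theta(Rr_k,t_k)\le CR^{1-\e/2}\Theta(r_k,t_k)$. The odd part of the limit $\vartheta$ is caloric and grows sublinearly, so it is zero. Hence $\vartheta$ is positive in both half-spaces for $t\ge-2$. This contradicts $\Tl(r_k,t_k)/\Theta(r_k,t_k)\to0$.

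\step{4: Proof of (\ref{eq:past})}
By Corollary \ref{cor:speed}, $t\le t_0+C\sqrt r$. Let $z(x,s)$ be either $|x_n|$ or $\theta(x,s-\tau)$ with $\tau\ge0$. We consider the radii $\rho_j=8^{-j}\rho_0\ge r$, with $\rho_0$ small and fixed, and write $Q^j=Q_{\rho_j}^-(x_0,t)$, $\Theta_j=\Theta(\rho_j,t)$, $\Tl_j=\Tl(\rho_j,t)$. With a constant $K$ to be chosen, define
$$\Lambda_0=0,\qquad Z_j=\avg_{Q^j}(z-\Lambda_j\theta)_+,\qquad \Lambda_{j+1}=\Lambda_j+KZ_j/\Tl_j .$$

Rescale $Q^j$ to $Q_1^-$ and let $S=Z_j+\Lambda_j\Theta_j$, so that $\avg z\le S$. By Theorem \ref{th:drift}, the $L^2(Q_{1/2}^-)$ norms of $\nabla z$ and $\Lambda_j\nabla\theta$ are at most $CS$. By (\ref{eq:window}), the rescaled drift has $L^2$ norm at most $C\rho_j^\alpha$. The same is true of the drift shifted by $\tau$, unless $z\equiv0$ in $Q^j$, by Corollary \ref{cor:speed}. On $\{u=0\}$ we have $z\le C\rho_j^{\beta/2}S$, by (\ref{eq:slab}) or by the monotonicity of $u$. In $\{u>0\}$ we have $L\theta=0$. So Kato's inequality shows that $y=(z-\Lambda_j\theta-2C\rho_j^{\beta/2}S)_+$ satisfies
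$$-Hy\le f\ \mbox{ in }Q_{1/2}^-,\qquad f\ge0,\qquad\|f\|_{L^1}\le C\rho_j^\alpha S .$$
Let $-H\phi=f$ with zero boundary values. Then $\phi\ge0$, $\|\phi\|_{L^1}\le C\rho_j^\alpha S$, and the mean value inequality for $y-\phi$ gives
$$y\le C'Z_j+\phi\quad\mbox{in }Q_{1/8}^- .$$
Given $d>0$, if $\rho_0$ is small, the Harnack inequality gives $\theta\ge c_d\Tl_j$ in $Q_{1/8}^-\cap\{|x_n|\ge d\}$. With $K=C'/c_d$, the term $C'Z_j$ is absorbed there by $(\Lambda_{j+1}-\Lambda_j)\theta$. Therefore
$$Z_{j+1}\le Cd\,Z_j+C\rho_j^{\beta/2}S .$$
Put $\zeta_j=Z_j/\Tl_j$. We use $\Tl_{j+1}\ge c\Tl_j$ and (\ref{eq:sides}) with $\e=\beta/4$, and we choose first $d$ and then $\rho_0$ small. This gives
$$\zeta_{j+1}\le\tfrac12\zeta_j+C\rho_j^{\beta/4}\Lambda_j,\qquad \Lambda_{j+1}=\Lambda_j+K\zeta_j .$$
So $\Lambda_j+2K\zeta_j$ grows at each step by a factor of at most $1+C\rho_j^{\beta/4}$, and it is bounded independently of $j,t,\tau$. Hence $\avg_{Q^j}z\le C\Theta_j$. We decrease $r_1$ to at most $\rho_0/2$ and take $\rho_j\in[2r,16r)$. Theorem \ref{th:drift} and (\ref{eq:doubling}) give $z\le C\Theta(r,t)$ in $Q_r^-(x_0,t)$, which is (\ref{eq:past}).\qed

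\section{Decay estimates}\label{sec:decay}

A {\it piece} is a set $\A$ of sheet points, of small diameter, on which the constants of (\ref{eq:window}), Theorem \ref{th:point} ii) and Proposition \ref{pro:temp} are uniform, and on which $e_X$ is within $1/100$ of a fixed unit vector $e$. The sheet points form a countable union of pieces. We apply (\ref{eq:slab}) at the earlier of two points of $\A$, and find that the spatial projection of $\A$ lies on a graph over $e^\perp$ with Lipschitz constant $1/10$. From now on constants and the upper bound for the radii may depend on $\A$.

We suppose that for some $\sigma\in(0,1)$ and all $X\in\A$
\begin{equation}\label{eq:sigma}
\|u(X+\cdot)-p_X\|_{L^\infty(Q_r^-)}+M(X,r)\le Cr^{2+\sigma}.
\end{equation}
This is true for $\sigma=\beta$, and we shall improve $\sigma$. With $\kappa=\min(3,2+\frac32\sigma)$, we define the excess
$$E(X,r)=r^\kappa+M(X,r)+\min_{h\in\Od_X}\|u(X+\cdot)-p_X-h\|_{L^\infty(Q_r^-)} .$$
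It is nondecreasing in $r$ and at most $Cr^{2+\sigma}$. A minimizer $h$ satisfies $r^{-2}\|h\|_{L^\infty(B_r)}^2\le Cr^{2+2\sigma}=o(r^\kappa)$. So (\ref{eq:Ph}) gives
\begin{equation}\label{eq:EP}
|u-P_h|+r^2|\Delta P_h-1|\le CE(X,r)\quad\mbox{in }Q_r^-(X).
\end{equation}
Since $P_h$ does not depend on time, Proposition \ref{pro:temp} gives
\begin{equation}\label{eq:ETheta}
c\,r^3\le r^2\,\Theta(X,r)\le CE(X,r).
\end{equation}

\subsection{The time needed to melt a sheet}

\begin{lem}\label{lem:clean}{\bf (Melting time)}\\
Let $X\in\A$, and let $u(x_1,t_1)=0$ with $|x_1-x_0|\le r$ and $t_1\ge t_0$. Then
$$c\,(t_1-t_0)\,\Theta(X,r)\le\int_{t_0}^{t_1}\Theta_X(r,s)\,ds\le CE(X,2r).$$
\end{lem}

\pf{Lemma \ref{lem:clean}}
The first inequality follows from (\ref{eq:past}) and (\ref{eq:doubling}). Call the integral $I$. By (\ref{eq:doubling}), $\Theta_X(2r,s)\le C\Theta_X(r,s')$ if $s'\ge t_0$ and $|s-s'|\le8r^2$. So (\ref{eq:ETheta}) settles the case $t_1-t_0\le8r^2$.

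Otherwise $Q=Q_{2r}^-(x_0,t_1)$ lies after $t_0$. We have $t_1-t_0\le C\sqrt r$. By (\ref{eq:holder}) and (\ref{eq:window}),
$$M((x_0,t_1),2r)\le M(X,2r)+Cr^\alpha I .$$
Let $S=E(X,2r)+r^\alpha I$, let $P=P_h$ be as in (\ref{eq:EP}) for the radius $2r$, and let $H\phi=\div F+1-\Delta P$ in $Q$ with zero boundary values. Then $|\phi|\le CS$. For a suitable $C'$, the function $y=u-P-\phi+C'S$ is supercaloric in $Q$ and satisfies
$$y\ge u-u(\cdot,t_0)\ge0,\qquad y(x_1,t_1)\le CS .$$
The lower bound for the heat kernel of $B_{2r}$ and (\ref{eq:doubling}) give
$$CS\ge c\avg_{B_r}y(\cdot,t_1-r^2)\ge c\int_{t_0}^{t_1-r^2}\avg_{B_r}\theta\ge cI .$$
We conclude by absorbing $r^\alpha I$.\qed

\subsection{The no-slip condition}

Until the end of this section, $n=3$. Define
$$\En(x_0,r)=r^3\int_0^T\|\nabla v(\cdot,t)\|^2_{12/7,r}\,dt .$$

\begin{lem}\label{lem:noslip}{\bf (The memory term costs dissipation)}\\
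For $X\in\A$,
$$M(X,r)\le Cr^\alpha E(X,2r)+C\big(r^3\,\Theta(X,r)\,\En(x_0,2r)\big)^{\frac12}.$$
\end{lem}

\pf{Lemma \ref{lem:noslip}}
Write $E=E(X,2r)$ and $\Theta=\Theta(X,r)$. With the notation of Section \ref{sec:growth}, let $S(t)=S_j$ for $t\in I_j$, and put
$$I(t)=\int_t^{t_0}S(s)\,ds,\qquad \eta(t)=\frac{|B_{2r}\cap\{u(\cdot,t)=0\}|}{|B_{2r}|}.$$
We have $S\le C\Theta$ by (\ref{eq:past}), and $I\le Cr^2$ by (\ref{eq:Sj}).

\step{1: The heat still to come is bounded by the remaining ice}
We claim that for a.e. $t<t_0$
\begin{equation}\label{eq:ice}
I(t)\le C_1\big(E+r^2\eta(t)\big).
\end{equation}
Summing (\ref{eq:Sj}), and using (\ref{eq:ETheta}) for the two earliest intervals, we get
$$I(t)\le C\avg_{B_{3r/2}}\big(u(\cdot,t_0)-u(\cdot,t)\big)+CE .$$
Let $P=P_h$ be as in (\ref{eq:EP}) for the radius $2r$, and let $\Delta\phi=\div F(\cdot,t)+1-\Delta P$ in $B_{2r}$ with zero boundary values. By (\ref{eq:ell}) and $\theta\ge0$, the function $y=P+\phi-u(\cdot,t)+C'E$ satisfies
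$$\Delta y\le\chi_{\{u(\cdot,t)=0\}},\qquad y\ge u(\cdot,t_0)-u(\cdot,t)\ge0,\qquad y\le CE\ \mbox{ on }\{P=0\}.$$
Let $V\ge0$ be the Newtonian potential of $B_{2r}\cap\{u(\cdot,t)=0\}$. Then $y+V$ is nonnegative and superharmonic, so $y+V\ge c\avg_{B_{3r/2}}y$ in $B_r$. We average this over the graph $\{P=0\}\cap B_r$. On this graph the mean of $|\cdot-x|^{-1}$ is at most $C/r$ for every $x$, so the mean of $V$ is at most $Cr^2\eta(t)$. This proves (\ref{eq:ice}).

\step{2: Conclusion}
We have $M(X,r)\le r\int_{-\infty}^{t_0}\|v\|_{4,r}\,S\,dt$. By (\ref{eq:holder}), (\ref{eq:window}) and Corollary \ref{cor:speed}, the interval where $I\le2C_1E$ contributes at most $Cr^\alpha(E+r^2\Theta)\le Cr^\alpha E$.

At earlier times $\eta\ge cI/r^2$. The velocity vanishes on the ice, and $4$ is the Sobolev exponent of $12/7$. So the Sobolev--Poincar\'e inequality gives
$$\|v\|_{4,r}\le C\eta^{-1/4}\,r\,\|\nabla v\|_{12/7,2r}.$$
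Since $I'=-S$, these times contribute at most
$$Cr^2\Big(\int\|\nabla v\|^2_{12/7,2r}\,S\,dt\Big)^{\frac12}\Big(\int\frac{r\,S}{\sqrt I}\,dt\Big)^{\frac12}\le Cr^2\big(r^{-3}\,\Theta\,\En(x_0,2r)\big)^{\frac12}\,r .$$
This is the second term in the statement.\qed

\begin{pro}\label{pro:discard}{\bf (The memory term is negligible at almost every time)}\\
After we remove the points whose times lie in a null set, $\A$ is a countable union of pieces on each of which
\begin{equation}\label{eq:negl}
M(X,r)\le\e(r)\,E(X,8r),
\end{equation}
where $\e(r)\to0$ as $r\to0$, uniformly in $X$.
\end{pro}

\pf{Proposition \ref{pro:discard}}
\step{1: A Carleson estimate}
For large $k$, let $r_k=2^{-k}$ and let $Y_k$ be a maximal $r_k$-separated subset of the spatial projection of $\A$. The balls $B_{r_k/2}(y+2r_ke)$, with $y\in Y_k$, lie at distance comparable to $r_k$ from the Lipschitz graph. So they have bounded overlap, as $y$ and $k$ both vary. On such a ball, $\|\nabla v\|_{12/7,4r_k}^{12/7}$ (centered at $y$) is bounded by a constant times the spatial maximal function of $|\nabla v|^{12/7}$. The maximal theorem in $L^{7/6}$ gives
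$$\sum_k\sum_{y\in Y_k}\En(y,4r_k)\le C\int_0^T\!\!\int_D|\nabla v|^2<\infty .$$
We can thus choose $\e_k\to0$ such that $\sum_k\e_k^{-1}\sum_{y\in Y_k}\En(y,4r_k)<\infty$.

\step{2: The exceptional times}
Call $X\in\A$ {\it $k$-bad} if $\Theta(X,r_k)\,\En(x_0,2r_k)>\e_kE(X,4r_k)$. Consider two $k$-bad points within spatial distance $r_k$ of the same $y\in Y_k$. We apply Lemma \ref{lem:clean} at the earlier one, with radius $2r_k$, and find that their times differ by at most $C\e_k^{-1}\En(y,4r_k)$. By the Borel--Cantelli lemma, the points which are $k$-bad for infinitely many $k$ have their times in a null set.

We sort the other points according to the last $k$ for which they are bad. If $X$ is not $k$-bad, Lemma \ref{lem:noslip} and $r_k^3\le E(X,r_k)$ give
$$M(X,r_k)\le C\big(r_k^\alpha+\sqrt{\e_k}\big)\,E(X,4r_k).$$
As $M$ and $E$ are monotone, (\ref{eq:negl}) follows.\qed

\subsection{Almost cubic decay}

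\begin{pro}\label{pro:decay}{\bf (Decay of the excess)}\\
Let $\A$ satisfy (\ref{eq:sigma}) and (\ref{eq:negl}), and let $2<\lambda<\kappa$. Then
\begin{equation}\label{eq:decay}
E(X,\rho)\le C_\lambda\,(\rho/r)^\lambda\,E(X,r)\quad\mbox{for }X\in\A,\ 0<\rho\le r,
\end{equation}
and (\ref{eq:sigma}) holds with $2+\sigma$ replaced by $\lambda$.
\end{pro}

\pf{Proposition \ref{pro:decay}}
\step{1: Choice of the scales}
Suppose that $E(X_k,\rho_k)/\rho_k^\lambda\ge kE(X_k,R_k)/R_k^\lambda$ with $\rho_k\le R_k$. Fix $\lambda_0$ with $2<\lambda_0<\min(\lambda,2+\sigma)$. The function
$$s\mapsto\frac{E(X_k,s)}{s^\lambda+\rho_k^{\lambda-\lambda_0}s^{\lambda_0}}$$
is bounded on $(0,R_k]$. Let $r_k$ be a point where it is at least half of its supremum, and let $E_k=E(X_k,r_k)$. Then
$$\frac{E_k}{r_k^\lambda}\ge\frac k4\,\frac{E(X_k,R_k)}{R_k^\lambda},\qquad E(X_k,Rr_k)\le2\max(R^\lambda,R^{\lambda_0})\,E_k\quad\mbox{for }R\le R_k/r_k .$$
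The first inequality gives $R_k/r_k\to\infty$ and $E_k\ge\frac k4r_k^\kappa$. The second one and (\ref{eq:negl}) give $M(X_k,Rr_k)=o(E_k)$ for each $R$.

\step{2: The limit}
Let $h_k$ be a minimizer at the radius $r_k$. By the equivalence of norms on $\Od$, the functions $q_k$ of Lemma \ref{lem:comp} are bounded in each $Q_R^-$. They subconverge to an admissible $q$, whose distance from $\Od$ in $L^\infty(Q_R^-)$ is at most $2\max(R^\lambda,R^{\lambda_0})$. This also bounds $q^e$. Since $\lambda_0>2$, Lemma \ref{lem:liouville} gives $q^e=0$.

So $q$ is odd and caloric. The interior estimates as $R\to\infty$ give $D^4q=0$ and $\nabla q_t=0$. As $q_t$ is odd, it vanishes, and $q\in\Od$. By (\ref{eq:nonconc}), $q_k\to q$ uniformly in $Q_1^-$. Then all three terms of $E(X_k,r_k)$ are $o(E_k)$, which is absurd. This proves (\ref{eq:decay}).

\step{3: Improvement of (\ref{eq:sigma})}
We now have $E(X,r)\le Cr^\lambda$, so minimizers satisfy $|h_r-h_{r/2}|\le Cr^\lambda$ in $B_r$. Their linear and quadratic parts tend to zero, by (\ref{eq:sigma}). We sum over smaller dyadic radii for these parts, and over larger dyadic radii for the cubic part. This gives $|h_r|\le Cr^\lambda$ in $B_r$.\qed

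We apply Propositions \ref{pro:discard} and \ref{pro:decay} alternately. After finitely many rounds we reach $\kappa=3$. With Lemma \ref{lem:clean} and (\ref{eq:ETheta}), one more round gives the following.

\begin{cor}\label{cor:final}{\bf (Good pieces)}\\
Let $n=3$. Outside a null set of times, the sheet points form a countable union of pieces $\A$ with $\kappa=3$ on which (\ref{eq:negl}) holds, (\ref{eq:sigma}) holds for all $\sigma<1$, and (\ref{eq:decay}) holds for all $\lambda<3$. For every $\e>0$,
\begin{equation}\label{eq:almost}
|t_1-t_0|\le C_\e|x_1-x_0|^{2-\e}\quad\mbox{for }(x_0,t_0),(x_1,t_1)\in\A .
\end{equation}
\end{cor}

\section{Proof of Theorem \ref{th:main}}\label{sec:main}

Estimate (\ref{eq:almost}) just fails to show that the times of $\A$ form a null set. To close the gap we distinguish the scales at which $\A$ fills its surface from those at which it has holes.

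\subsection{Dense scales}

Let $n=3$, let $\A$ be as in Corollary \ref{cor:final}, and let $\pi$ be the projection of space-time on $e^\perp$. For $\delta<1/100$, we call $r$ a {\it $\delta$-dense scale} at $X\in\A$ if every point of the disc with center $\pi X$ and radius $r$ is within $\delta r$ of $\pi\A$. Set
$$\overline E(X,r)=\sup\big\{E(X_1,r):\ X_1\in\A,\ |x_1-x_0|\le r\big\},\qquad \Phi(X,r)=\frac{\overline E(X,r)}{r^2\,\Theta(X,r)} .$$

\begin{lem}\label{lem:chain}{\bf (Chains)}\\
Let $r$ be $\delta$-dense at $X$, and let $X_1=(x_1,t_1)\in\A$ with $|x_1-x_0|\le r/2$. Then, with $C$ independent of $\delta$,
\begin{equation}\label{eq:chain1}
t_1-t_0\le C\delta^{1/4}\,\Phi(X,r)\,r^2,
\end{equation}
and for $t_1-r^2\le s\le t_1$,
\begin{equation}\label{eq:chain2}
|u(\cdot,s)-u(\cdot,t_0)|\le C\big(\delta^{1/4}+\Phi(X,r)^{-1}\big)\,\overline E(X,r)\quad\mbox{in }B_r(x_0).
\end{equation}
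\end{lem}

\pf{Lemma \ref{lem:chain}}
We follow the segment from $\pi X$ to $\pi X_1$ and join $X$ to $X_1$ by at most $C/\delta$ points of $\A$. They lie within $r$ of $x_0$, and consecutive ones are at spatial distance at most $4\delta r$. Let $Y$ be the earlier end of a link, and let $J$ be the time interval of the link. By (\ref{eq:doubling}), Lemma \ref{lem:clean} and (\ref{eq:decay}) with $\lambda=5/2$,
$$\int_J\Theta_X(r,s)\,ds\le C\delta^{-\frac54}\int_J\Theta_Y(4\delta r,s)\,ds\le C\delta^{-\frac54}E(Y,8\delta r)\le C\delta^{\frac54}\,\overline E(X,r).$$
Summing over the links, we get $|\int_{t_0}^{t_1}\Theta_X(r,s)\,ds|\le C\delta^{1/4}\overline E(X,r)$. The first inequality of Lemma \ref{lem:clean} gives (\ref{eq:chain1}). For (\ref{eq:chain2}), it only remains to integrate $\theta$ over an interval of length at most $r^2$ before $t_0$, and there we use (\ref{eq:past}).\qed

\begin{lem}\label{lem:center}{\bf (Change of center)}\\
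Let $X,X_1\in\A$ with $|x_1-x_0|\le r$, and let $h\in\Od_X$ with $|h|\le Kr^{11/4}$ in $B_r$. There is $h_1\in\Od_{X_1}$ such that
$$\big|(p_X+h)(\cdot-x_0)-(p_{X_1}+h_1)(\cdot-x_1)\big|\le C_K\,r^{7/2}\quad\mbox{in }B_{2r}(x_0).$$
\end{lem}

\pf{Lemma \ref{lem:center}}
Let $\ell=e_X\cdot(x-x_0)$ and $\ell_1=e_{X_1}\cdot(x-x_1)$. By Lemma \ref{lem:clean} and (\ref{eq:sigma}) with $\sigma=3/4$, we have $|\ell^2-\ell_1^2|\le Cr^{11/4}$ in $B_{2r}(x_0)$. So $|\ell-\ell_1|\le Cr^{7/4}$ there, and
$$\tfrac12\ell^2=\tfrac12\ell_1^2+\ell_1(\ell-\ell_1)+O(r^{7/2}).$$
The derivative of $\ell-\ell_1$ along $e_{X_1}$ is $-\frac12|e_X-e_{X_1}|^2=O(r^{3/2})$. Thus the middle term belongs to $\Od_{X_1}$ up to $O(r^{7/2})$. Finally, a rigid motion which displaces the points of $B_{2r}(x_0)$ by $O(r^{7/4})$ carries $\Od_X$ to $\Od_{X_1}$. It changes $h$ by $O(r^{7/2})$.\qed

\begin{pro}\label{pro:contract}{\bf (Decay at dense scales)}\\
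There are a dyadic $\rho\in(0,1)$ and constants $\delta_1,C_0,r_1>0$ such that, if $r\le r_1$ is $\delta_1$-dense at $X\in\A$, then
$$\Phi(X,\rho r)\le\tfrac12\Phi(X,r)\quad\mbox{or}\quad\Phi(X,r)\le C_0 .$$
\end{pro}

\pf{Proposition \ref{pro:contract}}
\step{1: Construction of a limit}
Let $\rho\le2^{-8}$ be dyadic, to be chosen. If the statement fails for this $\rho$, there are $X_k$ and $\delta_k$-dense scales $r_k$, with $r_k,\delta_k\to0$, $\Phi(X_k,r_k)\to\infty$ and $\Phi(X_k,\rho r_k)>\frac12\Phi(X_k,r_k)$. Let $E_k=\overline E(X_k,r_k)$. By (\ref{eq:ETheta}) and (\ref{eq:negl}),
\begin{equation}\label{eq:small}
r_k^3+M(Y,r_k/8)=o(E_k)
\end{equation}
for all $Y\in\A$ within spatial distance $r_k$ of $X_k$. Let $h_k$ be a minimizer for $E(X_k,r_k)$. Lemma \ref{lem:comp} gives an admissible limit $q$ in $Q_{1/8}^-$ with $|q|\le1$. By (\ref{eq:chain2}), $q$ does not depend on time.

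\step{2: The limit is odd}
Let $y\in\Pi\cap B_{1/16}$. By density, there are $Y_k\in\A$ whose rescaled positions tend to $y$. Here we use that these positions approach $\Pi$, by the estimate for $\ell-\ell_1$ above. For $s<1/16$, (\ref{eq:decay}) gives $E(Y_k,sr_k)\le Cs^{5/2}E_k$. By (\ref{eq:chain2}), Lemma \ref{lem:center} and (\ref{eq:small}), we can replace the time of $Y_k$ by that of $X_k$, and $p_{Y_k}+\Od_{Y_k}$ by $p_{X_k}+\Od_{X_k}$, with an error $o(E_k)$. Hence $|q^e|\le Cs^{5/2}$ in $B_s(y)$.

So $q^e$ is harmonic on each side of $\Pi$ and has zero Cauchy data on $\Pi\cap B_{1/16}$. It follows that $q^e=0$, and $q$ is odd and harmonic.

\step{3: Contradiction}
The cubic Taylor polynomial $h$ of $q$ belongs to $\Od$, and $|q-h|\le C|x|^4$ in $B_{1/16}$. By (\ref{eq:nonconc}), $|q_k-h|\le C\rho^4+o(1)$ in $Q_{2\rho}^-$. We use (\ref{eq:chain2}), Lemma \ref{lem:center} and (\ref{eq:small}) again, now to pass from $X_k$ to any point of $\A$ within $\rho r_k$ of it. This gives
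$$\overline E(X_k,\rho r_k)\le\big(C\rho^4+o(1)\big)E_k .$$
By (\ref{eq:doubling}), $\Phi(X_k,\rho r_k)\le(C\rho^{3/4}+o(1))\,\Phi(X_k,r_k)$, with $C$ independent of $\rho$. This is a contradiction if $\rho$ is small.\qed

\subsection{Conclusion}

\pf{Theorem \ref{th:main}}
The continuity of $\theta$ is part of Proposition \ref{pro:growth}. By Theorem \ref{th:point}, we only have to show that the ordinary times at which some $p_X$ belongs to $\Psing$ form a null set.

\step{1: Singular points on curves}
Let $p_X$ have rank at least two. Near $x_0$, the set $\{u(\cdot,t_0)=0\}$ lies in an arbitrarily thin double cone around a line. We split these points into countably many sets of small diameter, with uniform constants and almost parallel lines. We use the cone at the earlier of two points, and find that each set projects into a Lipschitz curve. On it $|t_1-t_0|\le C|x_1-x_0|^{3/2}$, by Corollary \ref{cor:speed} with $\mu=0$. So its times are covered by $Cr^{-1}$ intervals of length $Cr^{3/2}$, and they form a null set.

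If $n=2$, a piece of sheet points also projects into a Lipschitz curve. On it $|t_1-t_0|\le C|x_1-x_0|^{1+\beta}$, by Lemma \ref{lem:clean} and (\ref{eq:ETheta}). This proves the theorem in the plane.

It remains to treat a piece $\A$ from Corollary \ref{cor:final}. Fix $\delta\le\delta_1$ and a large integer $k$, and consider the scales $s_j=\rho^jr_1$ for $0\le j<k$. We may take $r_1$ dyadic. Let $\nu(X)$ be the number of these scales which are not $\delta$-dense at $X$.

\step{2: Points with few holes}
By (\ref{eq:doubling}) and (\ref{eq:ETheta}), we always have $\Phi(X,s_{j+1})\le C_1\Phi(X,s_j)$ and $\Phi(X,s_0)\le C$. Consider
$$\Psi_j=\log_2\max\big(\Phi(X,s_j),\,C_0C_1\big).$$
It increases by at most $\log_2C_1$ at any step. By Proposition \ref{pro:contract}, it does not increase at a dense scale, and there it drops by at least $1$ if $\Phi(X,s_j)\ge2C_0C_1$. So there are at most $C+\nu(X)\log_2C_1$ dense scales of the last kind.

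Hence there is $\eta>0$, independent of $\delta$, with the following property for large $k$. If $\nu(X)\le\eta k$, then $X\in\A_j$ for at least $k/2$ indices $j$, where
$$\A_j=\big\{X\in\A:\ s_j\mbox{ is $\delta$-dense at }X\mbox{ and }\Phi(X,s_j)\le2C_0C_1\big\}.$$
We split $\A_j$ into $Cs_j^{-2}$ sets of spatial diameter at most $s_j/2$. We apply (\ref{eq:chain1}) at the earlier of two points, and find that the times of each set lie in an interval of length $C\delta^{1/4}s_j^2$. So the times of $\A_j$ lie in a set of measure at most $C\delta^{1/4}$. By Chebyshev's inequality, the times of the points with $\nu(X)\le\eta k$ lie in a set of measure at most $2C\delta^{1/4}$.

\step{3: Points with many holes}
Call a dyadic square $S\subset e^\perp$, of side $l\le r_1$, {\it porous} if it meets $\pi\A$ and $3S$ contains a point at distance more than $\delta l$ from $\pi\A$. On the disc of radius $\delta l/2$ around that point, the distance to $\pi\A$ lies between $\delta l/2$ and $4l$. So these discs overlap at most $C(\delta)$ times, and
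$$\sum_{S\subset S_0,\ S\ {\rm porous}}|S|\le C(\delta)\,|S_0|\quad\mbox{for every dyadic square }S_0 .$$
By the John--Nirenberg inequality, the set of points which lie in at least $\eta k$ porous squares has area at most $Ce^{-ck}$, with $c=c(\delta)>0$. If $\nu(X)>\eta k$, the dyadic square of side $s_k=\rho^kr_1$ which contains $\pi X$ lies in this set. There are at most $Ce^{-ck}s_k^{-2}$ such squares. By (\ref{eq:almost}), the corresponding times have outer measure at most $C_\e e^{-ck}s_k^{-\e}$. This tends to zero as $k\to\infty$, if $\e$ is small.

Therefore the times of $\A$ have outer measure at most $2C\delta^{1/4}$, with $C$ independent of $\delta$. We let $\delta\to0$, and the theorem is proved.\qed

\section{Proof of Theorem \ref{th:sharp}}\label{sec:sharp}

We prescribe a temperature whose liquid region sharpens into a cone, and then solve for an axisymmetric velocity. We shift time so that the cone is reached at $t=0$, starting from $t=-1$. Let $\e\in(0,1/2)$, $z=x_3\in(0,1)$ and $\xi=|x'|^2$.

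\medskip
\step{1: The temperature for $t<0$}
Set
$$s_1=\frac{4\xi}{z^2},\qquad s_2=\frac{-t}{z^{2-\e}},\qquad w=1-s_1-s_2 .$$
The liquid region will be $\{w>0\}$. It is empty for $t\le-1$, and it increases to the cone $\{z>2|x'|\}$. A {\it symbol} is a smooth function of $(s_1,s_2,z^\e)$ on the compact range of these variables in the liquid. The operators $z\dd_z$, $z^2\dd_\xi$, $z^2\dd_t$ and $z^2\Delta$ preserve symbols. We have
$$zw_z=2s_1+(2-\e)s_2\ge1-w,\qquad z^2w_\xi=-4,\qquad z^2|\nabla w|^2=16s_1+(zw_z)^2 .$$
For a symbol $c$ and $j\ge2$,
$$z^{2-\e}H(z^\e c\,w^j)=j(j-1)\,c\,z^2|\nabla w|^2\,w^{j-2}+w^{j-1}\cdot\mbox{symbol}.$$
In $\{w\le1/2\}$ we put $c_1=(z^2|\nabla w|^2)^{-1}$, and we choose symbols $c_2$ and $c_3$ successively so that $f_0=c_1w+c_2w^2+c_3w^3$ satisfies $z^{2-\e}H(z^\e f_0)=w^2\cdot\mbox{symbol}$.

For $0\le w\le w_0$, with $w_0$ small, we have $f_0\ge cw$, $z\dd_zf_0\ge c$ and $\dd_\xi f_0\le0$, where $c>0$. Let $\zeta$ be smooth and nondecreasing, equal to the identity near $0$, and equal to a constant $\zeta_0\in(0,1/16]$ on $[cw_0/2,\infty)$. Define
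$$\theta=z^\e\zeta(f_0)\ \mbox{ if }0\le w\le w_0,\qquad \theta=\zeta_0z^\e\ \mbox{ if }w\ge w_0,$$
and $\theta=0$ outside the liquid. Then $\theta\le1/16$ and $|\nabla\theta|\le Cz^{\e-1}$. By the choice of $c_1$, the Stefan condition $\theta_t=|\nabla\theta|^2$ holds on $\{w=0\}$. In the liquid,
$$\theta_z\ge cz^{\e-1},\qquad -Cz^{\e-2}\le\theta_\xi\le0,\qquad k:=\frac{H\theta}{2\theta_z}=\frac{w^2}z\cdot\mbox{symbol}.$$

\step{2: The velocity for $t<0$}
The level set of $\theta$ through a liquid point $(\xi,z)$ contains a graph $Z(\xi')$, $0\le\xi'\le\xi$, with $Z(\xi)=z$ and $0\le Z'\le C/Z$. Hence, for $0<\tau\le1$,
$$Z(\tau\xi)^2\ge\max\big(4\tau\xi,\ z^2-C\xi\big)\ge c\,\tau z^2 .$$
We use $(\xi,\theta)$ as coordinates and put $\bar k(\xi,\theta)=\int_0^1k(\tau\xi,\theta)\,d\tau$. In these coordinates $|\dd_\xi^i\dd_\theta^jk|\le Cz^{-1-2i-j\e}$. So for $i+j\le2$
$$|\dd_\xi^i\dd_\theta^j\bar k|\le Cz^{-1-2i-j\e}\int_0^1\tau^{-(1+j\e)/2}\,d\tau\le Cz^{-1-2i-j\e}.$$
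Going back to the coordinates $(\xi,z)$, we define
$$v=\big(-x'\,\dd_z\bar k,\ 2\,\dd_\xi(\xi\bar k)\big)$$
in the liquid, and $v=0$ elsewhere. Then $\div v=0$. The quantity $v\cdot\nabla\theta$ equals $2\theta_z$ times the derivative of $\xi\bar k$ in $\xi$ at fixed $\theta$. That is, $v\cdot\nabla\theta=2\theta_zk=H\theta$. Since $\bar k$ and its first derivatives vanish on $\{w=0\}$, so does $v$. Thus the equations of (\ref{eq:stefan}) hold for $t<0$, with $\chi=\chi_{\{w>0\}}$.

We have $|v|\le C/z$ and $|\nabla v|\le C/z^2$, and $v$ is supported in the part of the cone where $z\ge|t|^{1/(2-\e)}$. Therefore $\|v(t)\|_{L^b}$ is bounded for $b<3$, it grows at most logarithmically for $b=3$, and
$$\|\nabla v(t)\|_{L^2}^2\le C|t|^{-\frac1{2-\e}},\qquad \|v(t)\|_{L^b}\le C|t|^{-\frac{1-3/b}{2-\e}}\quad\mbox{for }b>3 .$$
As $2/a+3/b>1$, all the required norms are finite if $\e$ is small.

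\step{3: The vertex does not move for $t\ge0$}
Let $\theta_0$ and $\chi_0$ be the limits of $\theta$ and $\chi$ at $t=0$. For $t>0$ we take $v=0$, and we continue by the weak solution of the classical Stefan problem in $B_1$ with $\theta=0$ on $\dd B_1$. As in Lemma \ref{lem:red}, $\chi$ is nondecreasing, so $\theta$ stays positive in the cone $\{z>2|x'|\}$. The function $\tilde u=\int_0^t\theta$ satisfies
$$H\tilde u=1-\chi_0-\theta_0\quad\mbox{in }\{\tilde u>0\}.$$
Let $W=\frac1{16}z^{-2}(z^2-\xi)_+^2$ for $z>0$, and $W=0$ for $z\le0$. This function is of class $C^{1,1}$, and where it is positive
$$\Delta W=\frac1{16}\Big(-6+16\,\frac{\xi}{z^2}+6\,\frac{\xi^2}{z^4}\Big).$$
So $\Delta W\le1$ everywhere, and $\Delta W\le-1/16$ in $\{z>2|x'|\}$. This means that $\Delta W\le1-\chi_0-\theta_0$. The maximum principle in $\{\tilde u>W\}$ gives $\tilde u\le W$. Hence $\theta=0$ outside $\{z\ge|x'|\}$ for all $t\ge0$, and the theorem is proved.\qed

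\end{document}
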